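# Maximum weight independent set in even-hole-free graphs in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for Maximum Weight Independent Set in even-hole-free graphs. The best previous algorithm ran in quasi-polynomial time, and polynomial-time solvability was open even without weights. The algorithm is a dynamic program that stores optimal solutions with a bounded number of forced vertices. Its correctness rests on a new separator theorem for induced paths that alternate with respect to an independent set.

## 1. Introduction

A *hole* is an induced cycle with at least four vertices. A graph is *even-hole-free* if all its holes have odd length. Whether a maximum independent (stable) set can be found in polynomial time in these graphs is a long-standing question. See the survey [11] for background, and [8] for a statement of the problem in 2026.

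The main previous results are as follows.

- Husić, Thomassé and Trotignon [7] proved that the unweighted problem is fixed-parameter tractable in the solution size.
- Polynomial algorithms are known for subclasses, including the cap-free graphs [1], the pyramid-free graphs [5], and the graphs of bounded clique number [2].
- Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl [3] proved that even-hole-free graphs have tree-independence number $O(\log^{10}n)$. This gives the best previous running time for the whole class, $n^{O(\log^{10}n)}$. As they note, even an optimal bound on this parameter would give only quasi-polynomial time by their method, since the parameter can be logarithmic [9].

We settle the question.

**Theorem 1.** *There is a deterministic polynomial-time algorithm that, given an even-hole-free graph with integer vertex weights in binary, finds a stable set of maximum weight.*

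The degree of the polynomial is a very large constant, which we have not tried to optimize.

Throughout, *path* means nonempty induced path. A stable set $Y$ is *strong* if it meets every maximal clique. A path is *$Y$-alternating* if each of its edges has exactly one end in $Y$; one-vertex paths count. We write $N[Z]$ for the closed neighbourhood of $Z$. The structural result behind Theorem 1 is the following.

**Theorem 2.** *There is an integer $c$ with the following property. Let $G$ be even-hole-free, let $Y$ be a strong stable set of $G$, and let $T\subseteq Y$. Then there is $Z\subseteq Y$ with $|Z|\le c$ such that, for every vertex $v$, at most $|T|/3$ vertices of $T$ are joined to $v$ by a $Y$-alternating path in $G-N[Z]$.*

Apart from the minimax theorem, we use two external results.

**Fact A** ([6], [10]). *An $n$-vertex graph with no induced $C_4$ has $O(n^2)$ maximal cliques, and they can be listed in polynomial time.*

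**Fact B** ([2]; restated in [3, Section 1]). *There is an integer $d\ge1$ such that every $n$-vertex even-hole-free graph $H$ has a set $X$ of at most $d$ vertices for which every component of $H-N[X]$ has at most $n/2$ vertices.*

Section 2 derives Theorem 1 from Theorem 2, and Sections 3–7 prove Theorem 2. The exchange argument in Section 2 is a form of the augmenting-graph technique used in [7]. Lemma 8 is related to the analysis of paths across pyramids in [3]. The last step, from separating two vertices to a balanced separator, adapts a strategy of [2, 4].

## 2. The algorithm

Let $V(G)=\{v_1,\dots,v_n\}$ and $V_i=\{v_1,\dots,v_i\}$. Replace each weight $w(v_j)$ by $2^nw(v_j)+2^{j-1}$. Distinct vertex sets now have distinct weights, and an optimum for the new weights is optimal for the old ones.

Form $G^+$ by adding, for each maximal clique $K$ of $G$, a new vertex $s_K$ with neighbourhood $K$. The new vertices lie in no hole, so $G^+$ is even-hole-free. By Fact A, it has $O(n^2)$ vertices and can be built in polynomial time. Its maximal cliques are the sets $K\cup\{s_K\}$. In this section, neighbourhoods are taken in $G^+$.

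For a stable set $X$ of $G^+$, let $\mathrm{OPT}_i(X)$ be the unique maximum-weight stable subset of $V_i\setminus N[X]$. Let $c$ be the constant of Theorem 2.

Suppose that $|X|=3c+3$, that $|Z|\le c$, and that $X\cup Z$ is stable. Define $F_i(X,Z)$ to consist of

- the vertices of $(Z\cap V(G))\setminus X$, and
- all vertices $v$ for which there is $U\subseteq X$ with $|U|=2c+2$ such that
$$v\in \mathrm{OPT}_i((X\setminus B)\cup Z)\quad\text{for every }B\subseteq U\text{ with }|B|=c+1.$$

Each set $(X\setminus B)\cup Z$ here has at most $3c+2$ elements.

**Lemma 3.** *For every $i$ and every stable set $X$ of $G^+$ of size $3c+3$, there is a set $Z$ as above with $F_i(X,Z)=\mathrm{OPT}_i(X)$.*

*Proof.* Let $O=\mathrm{OPT}_i(X)$ and
$$Y=X\cup O\cup\{s_K:K\cap(X\cup O)=\emptyset\}.$$
This is a strong stable set of $G^+$. Let $Z$ be given by Theorem 2 for $G^+$, $Y$ and $T=X$. Put $A=O\setminus Z$, and note that $O\cap Z=(Z\cap V(G))\setminus X$. Say that $x\in X$ *reaches* $v$ if a $Y$-alternating path in $G^+-N[Z]$ joins them.

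*Claim. Let $B\subseteq X$ and $O'=\mathrm{OPT}_i((X\setminus B)\cup Z)$. Then every $v\in A\triangle O'$ is reached by a vertex of $B$.*

Let $C$ be the component of $G[A\triangle O']$ containing $v$. Both $A$ and $O'$ avoid $N[(X\setminus B)\cup Z]$. Hence $O'\triangle C$ is feasible for the problem defining $O'$, and $O\triangle C$ is stable.

Suppose that $C\cap O'$ avoids $N[B]$. Then $O\triangle C$ is feasible for the problem defining $O$. This contradicts the uniqueness of the two optima, because
$$w(O\triangle C)+w(O'\triangle C)=w(O)+w(O').$$

So $C$ meets $N[B]$, and we may take a shortest path from $B$ to $v$ in $G^+[B\cup C]$. Its vertices lie in $Y\cup O'$, and both of these sets are stable, so it is $Y$-alternating. The set $C$ avoids $N[Z]$. The first vertex of the path has no neighbour in $Z$, since $Y$ is stable. It is not in $Z$, since it lies in $C$ or has a neighbour there. This proves the claim.

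For each vertex $v$, Theorem 2 gives a set $U_v\subseteq X$ of size $2c+2$ none of whose elements reaches $v$. By the claim, for every $B\subseteq U_v$,
$$v\in\mathrm{OPT}_i((X\setminus B)\cup Z)\iff v\in A .$$
If $v\in A$, then $U_v$ witnesses the second condition in the definition of $F_i(X,Z)$. If $v\notin A$, no set $U$ witnesses it, because $|U\cap U_v|\ge c+1$. Hence $F_i(X,Z)=(O\cap Z)\cup A=O$. ∎

*Proof of Theorem 1.* For $i=0,\dots,n$, we compute the table of all $\mathrm{OPT}_i(X)$ with $X$ stable and $|X|\le3c+2$. For $i=0$, all entries are empty. Suppose that table $i$ is known.

First compute $\mathrm{OPT}_i(X)$ for every stable $X$ of size $3c+3$. To do so, try all $Z$, compute $F_i(X,Z)$ from the table, and keep the heaviest result that is a stable subset of $V_i\setminus N[X]$. This is correct by Lemma 3.

Now let $|X|\le3c+2$ and $v=v_{i+1}$. If $v\in N[X]$, then $\mathrm{OPT}_{i+1}(X)=\mathrm{OPT}_i(X)$. Otherwise $\mathrm{OPT}_{i+1}(X)$ is the heavier of
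$$\mathrm{OPT}_i(X)\qquad\text{and}\qquad\{v\}\cup\mathrm{OPT}_i(X\cup\{v\}).$$

The output is $\mathrm{OPT}_n(\emptyset)$. The algorithm uses $n^{O(c)}$ set operations, additions and comparisons. ∎

## 3. Preliminaries

From now on, $G$ is even-hole-free, and $O(1)$ means bounded by an absolute constant. We identify induced subgraphs with their vertex sets. Connected sets are nonempty, and "nonadjacent" vertices are distinct.

Two sets *touch* if they intersect or an edge joins them. Otherwise they are *anticomplete*. Paths are ordered, and $|P|$ is the number of vertices of $P$. For $P=p_1\dots p_n$, we write $P[i,j]=p_i\dots p_j$. Juxtaposition denotes concatenation.

**Lemma 4.**

(a) *The common neighbours of two nonadjacent vertices form a clique.*

(b) *If $A_1,A_2,A_3$ are pairwise anticomplete connected sets, then the vertices that touch all three form a clique.*

(c) ([7]) *A set with no stable subset of size $k+1$ is a union of fewer than $2^k$ cliques.*

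*Proof.* Part (a) holds because there is no induced $C_4$.

In (b), a vertex touching all three sets lies in none of them. Two nonadjacent such vertices would be joined by a path through each $A_i$. Two of these paths have the same parity and form an even hole.

For (c), use induction on $k$. If the set is not a clique, take nonadjacent $x,y$ in it. It is covered by its parts outside $N[x]$ and outside $N[y]$, together with the clique $N(x)\cap N(y)$. ∎

**Lemma 5.** *Let $\mathcal E$ be a family of two-element vertex sets. Either $\mathcal E$ has three pairwise anticomplete members, or there are $O(1)$ cliques whose union meets every member.*

*Proof.* Assume $\mathcal E\neq\emptyset$ and put $\varepsilon=2^{-22}$. By the minimax theorem, one of two cases holds.

In the first case, there is a random clique that meets each member with probability at least $\varepsilon$. The vertices that it contains with probability at least $\varepsilon/2$ form a set meeting every member. This set has no stable subset larger than $2/\varepsilon$, so Lemma 4(c) applies.

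In the second case, there is a random member $e$ that meets each clique with probability at most $\varepsilon$. Put $\pi(S)=\mathbb E|e\cap S|$. Then $\pi(V(G))=2$, and $\pi(K)\le2\varepsilon$ for every clique $K$. Call $v$ *heavy* if $\pi(N[v])\ge1/10$.

There are no 21 pairwise nonadjacent heavy vertices. Otherwise inclusion–exclusion and Lemma 4(a) would give $2\ge2.1-420\varepsilon$. By Lemma 4(c), the heavy vertices have total measure at most $2^{21}\varepsilon=1/2$.

Suppose that at most two members without heavy vertices have been chosen. The probability that $e$ contains a heavy vertex or touches a chosen member is at most $1/2+4/10<1$. We can therefore choose three pairwise anticomplete members greedily. ∎

**Lemma 6.** *Let a finite family of paths have costs in a totally ordered set. Either the first vertices of the paths form a clique, or there are two members $P^1,P^2$ with nonadjacent first vertices and a clique containing the first vertex of every member that is cheaper than at least one of $P^1,P^2$.*

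*Proof.* Sort the family by nondecreasing cost. Let $P^2$ be the earliest member whose first vertex is nonadjacent to that of an earlier member $P^1$. The first vertices of the members before $P^2$ form the required clique. ∎

## 4. Legs

An *$a$-path* is a path in $G-a$ whose first vertex, and no other, is adjacent to $a$.

Let $D$ be a connected set anticomplete to $a$. A *leg from $a$ to $D$* is an $a$-path disjoint from $D$ whose last vertex, and no other, has a neighbour in $D$. Whenever we speak of legs to $D$, these assumptions on $D$ are understood. If an $a$-path touches $D$, then its prefix ending at the first vertex that touches $D$ is a leg to $D$.

**Lemma 7.**

(a) *Let $L,L',L_0$ be legs from $a$ to $D$. If $L$ and $L'$ have the same last vertex and are both anticomplete to $L_0$, then $|L|\equiv|L'|\pmod2$.*

(b) *Let $z,z'\in N(a)$ be nonadjacent, and let $R$ be an $a$-path with first vertex $r$ that touches both. Then $r$ is adjacent to both, or one of them has a neighbour in $R-r$.*

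*Proof.* For (a), join the last vertices of $L$ and $L_0$ by a path through $D$. Together with $a$ and $L_0$, this path completes each of $L,L'$ to a hole, and both holes are odd.

For (b), neither $z$ nor $z'$ lies in $R-r$. If neither has a neighbour there, both touch $r$. Since they are nonadjacent, neither equals $r$. ∎

**Lemma 8 (three legs).** *Let $L_1,L_2,L_3$ be pairwise anticomplete legs from $a$ to $D$. Let $S$ be a connected set anticomplete to $a$, to $D$, and to the first vertices of the three legs. Then $S$ touches at most one of the legs.*

*Proof.* Take a minimal counterexample $S$. It is a path disjoint from the legs. After renumbering, only its first vertex touches $L_1$, only its last vertex touches $L_2$, and it is anticomplete to $L_3$. When $|S|=1$, the last assertion follows from Lemma 4(b), because $a$ touches all three legs.

For $i=1,2$, put $n_i=|L_i|$. Let $f_i$ and $l_i$ be the first and last positions on $L_i$ with a neighbour in $S$, so that $2\le f_i\le l_i\le n_i$. Let $K\subseteq D$ be the interior of a path between the last vertices of $L_1$ and $L_2$. The following three sets induce holes:
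$$\{a\}\cup L_1[1,f_1]\cup S\cup L_2[1,f_2],$$
$$\{a\}\cup L_1\cup K\cup L_2,$$
$$L_1[l_1,n_1]\cup K\cup L_2[l_2,n_2]\cup S.$$

The first shows that $f_1+f_2+|S|$ is even. The other two show that $l_1+l_2+|S|$ is odd. By symmetry, assume that $l_1-f_1$ is odd and $l_2-f_2$ is even. In particular, $f_1<n_1$. Therefore
$$L'=L_1[1,f_1]\;S\;L_2[l_2,n_2]$$
is a leg to $D$. It is anticomplete to $L_3$ and has the same last vertex as $L_2$. But
$$|L'|=f_1+|S|+n_2-l_2+1\equiv n_2+1\pmod 2,$$
contrary to Lemma 7(a). ∎

A path $R$ is *clean for* a path $P$ if $R$ is anticomplete to both ends of $P$, and the first vertex of $R$ is anticomplete to $P$.

**Lemma 9.** *Let $P,R,L_0$ be legs from $a$ to $D$, with $P$ and $R$ anticomplete to $L_0$. Suppose that $R$ touches $P$ and is clean for $P$. Let $u$ be the first vertex of $R$ that touches $P$. Then $u\notin P$, the vertex $u$ has no neighbour in $D$, and its neighbours in $P$ are exactly two consecutive interior vertices.*

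*Proof.* Let $E$ be the prefix of $R$ ending at $u$. By cleanness, $E-u$ is nonempty. It is anticomplete to $P$, so $u\notin P$. Write $P=p_1\dots p_n$, and let $p_f,p_l$ be the first and last neighbours of $u$ in $P$. Then $2\le f\le l\le n-1$.

Each unwanted case contradicts Lemma 4(b):

- If $u$ has a neighbour in $D$, then $a$ and $u$ both touch $E-u$, $P[1,f]$ and $D\cup L_0$.
- If $l\ge f+2$, then $a$ and $u$ both touch $E-u$, $P[1,f]$ and $P[l,n]\cup D\cup L_0$.
- If $l=f$ and $u$ has no neighbour in $D$, then $a$ and $p_f$ both touch $E$, $P[1,f-1]$ and $P[f+1,n]\cup D\cup L_0$. ∎

## 5. Reduction to paths of one parity

For nonadjacent $a,b$, an *$(a,b)$-link* is the interior of a path from $a$ to $b$. Equivalently, it is a leg from $a$ to $\{b\}$.

A *wire* is a triple $(a,b,W)$, with $a,b$ nonadjacent and $W\subseteq V(G)\setminus\{a,b\}$, such that all $(a,b)$-links contained in $W$ have the same parity. These are the *links of the wire*.

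A family of paths is *$k$-covered* if there is a list of at most $k$ cliques and wires such that every member meets a listed clique or contains a link of a listed wire as a subpath, in either direction. To cover a path, it suffices to cover one of its subpaths.

We will show that the family of all $(a,b)$-links is $O(1)$-covered. In the proofs, to *discard* a subfamily means to cover it and remove it from consideration. We also split families into boundedly many subfamilies and treat each separately.

**Lemma 10.** *If $z,z'\in N(a)$ are nonadjacent, then the $a$-paths touching both are $4$-covered.*

*Proof.* Let $R$ be such a path, with first vertex $r$. Discard the paths meeting the clique $N(z)\cap N(z')$.

If both $z$ and $z'$ have neighbours in $R-r$, then $R$ contains a link of $(z,z',V(G)\setminus N[a])$. This is a wire, since each of its links forms a hole with $z,a,z'$.

Otherwise, by Lemma 7(b) and symmetry, $z'$ has a neighbour in $R-r$ and $z$ does not. Then $r$ is adjacent to $z$ and nonadjacent to $z'$. The prefix of $R$ ending at the first neighbour of $z'$ is a $(z,z')$-link in
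$$W=\big((N(a)\cap N(z))\setminus N(z')\big)\ \cup\ \big(V(G)\setminus N[\{a,z\}]\big).$$
Every $(z,z')$-link in $W$ is an $a$-path with at least two vertices, so it forms a hole with $a$ and $z'$. Thus $(z,z',W)$ is a wire. The symmetric case needs one more wire. ∎

**Lemma 11.** *Let $L_0$ be a leg from $a$ to $D$, and let $x\in D$. The legs from $a$ to $D$ that are anticomplete to $L_0$ and end at a neighbour of $x$ are $2$-covered.*

*Proof.* For $j\in\{0,1\}$, let $W_j$ be the union of those legs whose size is congruent to $j$ modulo 2. Each of them is an $(a,x)$-link in $W_j$.

A vertex of $W_j$ with a neighbour in $D$ is the last vertex of one of these legs, and so is adjacent to $x$. Hence every $(a,x)$-link in $W_j$ is a leg to $D$, is anticomplete to $L_0$, and shares its last vertex with one of these legs. By Lemma 7(a), it has parity $j$. So $(a,x,W_j)$ is a wire. ∎

**Lemma 12.** *For every $k\ge0$ there is a constant $c_k$ with the following property. Let $L_0$ be a leg from $a$ to $D$. Let $U$ be a set anticomplete to $L_0$ that contains no $k+1$ pairwise anticomplete legs from $a$ to $D$. Then the legs from $a$ to $D$ contained in $U$ are $c_k$-covered.*

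*Proof.* We use induction on $k$. For $k=0$ there are no such legs. Let $k\ge1$. Below, $R$ denotes any leg not yet discarded, and $r$ is its first vertex.

**Step 1: a reference leg.** Apply Lemma 6 with size as cost. We may assume that it gives $P^1,P^2$ and a clique $K$. Discard the legs meeting $K$. By Lemma 10, also discard those touching the first vertices of both $P^1$ and $P^2$. Splitting into two subfamilies, we may fix $P=p_1\dots p_n\in\{P^1,P^2\}$ and assume that every $R$ is anticomplete to $p_1$.

The legs anticomplete to $P$ are covered by induction, applied to $U\setminus N[P]$. We may therefore assume that every $R$ touches $P$, and so that $n\ge2$.

Discard the legs meeting the clique $N(a)\cap N(p_2)$. Also discard those touching $p_n$. Their prefixes are covered by Lemma 11, with target $D\cup\{p_n\}$ and $x=p_n$.

If $r$ had a neighbour $p_j$ with $j\ge3$, then $\{r\}\cup P[j,n]$ would contain a leg that starts at $r$ and is shorter than $P$. This would put $r$ in $K$. Thus every remaining $R$ is clean for $P$.

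Let $E(R)$ be the prefix of $R$ ending at its first vertex that touches $P$. By Lemma 9, this vertex has no neighbour in $D$, and its neighbours in $P$ are $p_{f(R)}$ and $p_{f(R)+1}$ for some $2\le f(R)\le n-2$.

**Step 2: a late attachment.** Apply Lemma 6 to the remaining legs, with cost $-f(R)$. Discard and split as at the start of Step 1. We obtain a leg $Q$ such that every remaining $R$ is anticomplete to the first vertex of $Q$ and satisfies $f(R)\le f(Q)$.

Put $f=f(Q)$ and $E=E(Q)$, and let $u$ be the last vertex of $E$. Define
$$D_0=\{u,p_f,p_{f+1}\},\qquad D'=D\cup P[f,n]\cup\{u\}.$$
The path $L_0$ is a leg to $D'$. Let $R'$ be the prefix of $R$ that is a leg to $D'$. By Lemma 11, applied to each $x\in D_0$, discard all $R$ for which the last vertex of $R'$ has a neighbour in $D_0$.

**Step 3: nothing remains.** Suppose that $R$ remains, and put $S=R'-r$. The last vertex of $R'$ has a neighbour in $P\cup D$, so $R'$ contains $E(R)$. Thus $S$ is nonempty and touches $p_{f(R)}$. Since $S$ is anticomplete to $D_0$, we have $f(R)<f$.

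There are three pairwise anticomplete legs from $a$ to $D_0$:

- $E-u$;
- $P[1,f-1]$;
- the path that follows $L_0$, passes through $D$ to $p_n$, and follows $P$ back to $p_{f+2}$.

The set $S$ is anticomplete to $a$, to $D_0$, and to the first vertices of these legs. It touches the second leg. By Lemma 8, it is anticomplete to the other two. In particular, $S$ is anticomplete to $E\cup P[f,n]$. The last vertex of $R'$ therefore has a neighbour in $D$, and $R'=R$.

Let $i$ be least such that $p_i$ touches $S$. Then $2\le i\le f-1$ and $p_i\notin S$. Let $L_1$ be $P[1,i]$ followed by the suffix of $R$ starting at the last neighbour of $p_i$. Let $L_2=E\,P[f+1,n]$. Then $L_0,L_1,L_2$ are pairwise anticomplete legs from $a$ to $D$.

The path $P[i+1,f]$ touches both $L_1$ and $L_2$. Since $3\le i+1\le f<n$, it is anticomplete to $a$, $D$ and $p_1$. It is also anticomplete to the first vertices of $L_0$ and $L_2$. This contradicts Lemma 8. ∎

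**Proposition 13.** *For nonadjacent $a,b$, the family of all $(a,b)$-links is $O(1)$-covered.*

*Proof.* Consider the connected sets $D$ that contain $b$, are anticomplete to $a$, and admit eight pairwise anticomplete legs from $a$.

Suppose that there is no such set. The first vertex of any link is a one-vertex leg to the component of $G-N[a]$ containing $b$. So the first vertices of links contain no stable set of size eight, and Lemma 4(c) finishes the proof.

Otherwise choose such a set $D$ of minimum size, with legs $L_1,\dots,L_8$. By Lemma 4(b), $D\neq\{b\}$. Choose $x\in D\setminus\{b\}$ with $D-x$ connected.

There are no ten pairwise anticomplete legs to $D$. Indeed, $x$ would touch at most two of them by Lemma 4(b), and the others would be legs to $D-x$.

Every link has a prefix that is a leg to $D$, so it suffices to cover the legs $R$ to $D$. By Lemma 10, discard those touching the first vertices of two of the $L_i$. By Lemma 4(b), discard those containing a vertex that touches three of the $L_i$.

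For a remaining $R$, the two ends of $R$ together touch at most four of the $L_i$, and $R$ touches the first vertex of at most one. So there are three legs $L_i$ that are anticomplete to the ends of $R$ and whose first vertices are anticomplete to $R$. By Lemma 8, the interior of $R$ touches at most one of these three.

Hence $R$ is anticomplete to some $L_i$. For each $i$, apply Lemma 12 with $L_0=L_i$, $U=V(G)\setminus N[L_i]$ and $k=9$. ∎

## 6. The links of a wire

Let $(a,b,W)$ be a wire, and let $\mathcal F$ be a family of its links, each with at least two vertices.

- $\mathcal F$ is *splice-closed* if it contains every $(a,b)$-link formed by a nonempty prefix of a member followed by a nonempty suffix of a member.
- An *end pair* consists of two nonadjacent vertices that are both first vertices of members, or both last vertices of members.
- A *merge vertex* is a vertex $y\notin N[\{a,b\}]$ that lies on two members in which its predecessors are distinct and adjacent.

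**Proposition 14.** *If $\mathcal F$ is splice-closed, there is a list of $O(1)$ cliques, end pairs and merge vertices such that every member of $\mathcal F$ meets a listed clique, touches both vertices of a listed end pair, or touches a listed merge vertex.*

*Proof.* Add to $G[W\cup\{a,b\}]$ a new path from $a$ to $b$ whose nonempty interior $L_0$ has parity opposite to that of the links. The resulting graph is even-hole-free. We apply Lemmas 8 and 9 in this graph.

Any two members of $\mathcal F$ touch, since otherwise they form an even hole with $a$ and $b$. Lemma 9, with $D=\{b\}$, therefore gives the following.

> (∗) Let $R,X\in\mathcal F$, with $R$ clean for $X$. The first vertex $t$ of $R$ that touches $X$ is nonadjacent to $b$ and has exactly two neighbours in $X$. They are consecutive interior vertices. Following $R$ to $t$, and then $X$ from the second neighbour onward, gives a member of $\mathcal F$. In particular, the second neighbour is a merge vertex.

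In this proof, we discard members by adding cliques, end pairs or merge vertices to the list. Again $R$ denotes any remaining member, and $r$ is its first vertex.

**Step 1: a reference link.** Apply Lemma 5 to the pairs of ends of members. We may assume that three members have pairwise anticomplete pairs of ends. Discard every $R$ that touches two of their first vertices or two of their last vertices. Each remaining $R$ is anticomplete to both ends of one of the three members. Splitting into three subfamilies, fix this member $P^0$.

Apply Lemma 6, with size as cost, to all members of the original family $\mathcal F$ that have the same last vertex as $P^0$. If their first vertices form a clique $K$, put $P=P^0$. Otherwise the lemma gives two members and a clique $K$. In that case, discard every $R$ touching both of their first vertices, and split so that one of the two members, called $P$, has its first vertex anticomplete to every $R$.

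Write $P=p_1\dots p_n$. In both cases, every $R$ is anticomplete to $p_1$ and $p_n$. Also, $K$ contains the first vertex of every member that ends at $p_n$ and is shorter than $P$.

Discard the members meeting $K$ or $N(a)\cap N(p_2)$. If $r$ had a neighbour in $P$, its last such neighbour would be $p_j$ with $j\ge3$. Then $r\,P[j,n]$ would be a shorter member, which would put $r$ in $K$. So every remaining $R$ is clean for $P$.

**Step 2: a late merge.** Let $\mathcal E$ consist of all members of the original family $\mathcal F$ of the form $E\,P[f+1,n]$, where

- $2\le f\le n-2$,
- $|E|\ge2$ and $E$ is disjoint from $P$, and
- the edges between $E$ and $P$ are exactly those joining the last vertex of $E$ to $p_f$ and $p_{f+1}$.

By (∗), every remaining $R$ yields a member of $\mathcal E$ starting at $r$. Call its index $f(R)$.

Apply Lemma 6 to $\mathcal E$ with the lexicographic cost $(-f,\text{size})$. If the first vertices form a clique, we are done. Otherwise discard using the resulting clique and end pair, and split into two subfamilies. We obtain
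$$Q=q_1\dots q_m=E\,P[f+1,n]\in\mathcal E$$
such that every remaining $R$ is anticomplete to $q_1$, and no member of $\mathcal E$ starting at $r$ is cheaper than $Q$. In particular, $f(R)\le f$.

Discard the members meeting $N(a)\cap N(q_2)$. If $r$ had a neighbour in $Q$, its last such neighbour would be $q_j\in E$ with $j\ge3$. Then $r\,Q[j,m]$ would be a cheaper member of $\mathcal E$. Thus every remaining $R$ is clean for $Q$ as well.

Let $u$ be the last vertex of $E$, and put $y=p_{f+1}$. The members $P$ and $Q$ show that $y$ is a merge vertex. Discard every $R$ that touches a merge vertex in $\{u,p_f,y\}$.

**Step 3: nothing remains.** Suppose that $R$ remains. Let $t_P$ and $t_Q$ be its first vertices touching $P$ and $Q$, respectively. Neither equals $r$. Write $\{X,X'\}=\{P,Q\}$ so that $t_X$ is not earlier on $R$ than $t_{X'}$. Let $S$ be the subpath of $R$ from its second vertex to $t_X$. Write
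$$X=A\,x\,y\,B,\qquad X'=A'\,y\,B,$$
where $x\in\{p_f,u\}$ and $B=P[f+2,n]$.

The set $S$ is anticomplete to $\{x,y\}$. Indeed, $t_X$ is the only vertex of $S$ touching $X$, and it is nonadjacent to $y$. If it were adjacent to $x$, then (∗) would make $x$ a merge vertex, and $R$ would have been discarded.

The only edge between $E$ and $P[1,f]$ is $up_f$. Hence there are three pairwise anticomplete legs from $a$ to $\{x,y\}$: the paths $A$ and $A'$, and the path consisting of $L_0$, then $b$, then $B$ reversed. The set $S$ is anticomplete to $a$ and to the first vertices of these legs. However, it touches two of them:

- If $X=P$, then $t_P$ has the neighbour $p_{f(R)}\in A$, and $t_Q$ has a neighbour in $A'\cup B$.
- If $X=Q$, then $t_P$ has the neighbour $p_{f(R)}\in A'$, and $t_Q$ has a neighbour in $A\cup B$.

This contradicts Lemma 8. ∎

## 7. Alternating paths and the proof of Theorem 2

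Fix a strong stable set $Y$ of $G$. "Alternating" now means $Y$-alternating. A family of paths is *$k$-hit* if there is $Z\subseteq Y$ with $|Z|\le k$ such that every member meets $N[Z]$.

Since $Y$ is strong, every clique is contained in $N[y]$ for some $y\in Y$. So the paths meeting a given clique are $1$-hit. The paths touching a given vertex of $Y$ are also $1$-hit.

**Lemma 15.** *The alternating links of any wire $(a,b,W)$ are $O(1)$-hit.*

*Proof.* Divide the alternating links into classes according to whether the first vertex lies in $Y$ and whether the last vertex lies in $Y$. Let $j\in\{0,1,2\}$ be the number of negative answers for a class. We prove the assertion for each class by induction on $j$, simultaneously for all wires.

The one-vertex links lie in the clique $N(a)\cap N(b)$. Let $\mathcal F$ consist of the other links of the class.

The family $\mathcal F$ is splice-closed. To see this, suppose that $P,Q\in\mathcal F$ and that $P[1,i]\,Q[h,|Q|]$ is a link. It has the same parity as $Q$, so $i\equiv h-1\pmod2$. Within the class, the parity of a position determines membership in $Y$. Thus the new link is alternating and belongs to the class.

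Apply Proposition 14. The listed cliques are handled by $O(1)$ vertices of $Y$. Every merge vertex lies in $Y$, since otherwise its two adjacent predecessors would both lie in $Y$. It remains to hit the members $R$ that touch both vertices of a fixed end pair $\{z,z'\}$. By symmetry, assume that $z,z'$ are first vertices.

If the first vertices of the class lie in $Y$, then $N[z]$ meets all these members. This completes the case $j=0$.

Otherwise, first hit the members meeting the clique $N(z)\cap N(z')$. By Lemma 7(b) and symmetry, it remains to hit those $R$ in which $z$ has a neighbour after the first vertex. Let $R^*$ be the suffix of $R$ starting at the last neighbour of $z$. Then $zR^*$ is an $(a,b)$-link, and it belongs to $\mathcal F$ by splice-closure. So the first vertex of $R^*$ lies in $Y$.

The triple $(z,b,W\setminus N(a))$ is a wire, because prepending $z$ to any of its links gives a link of $(a,b,W)$. The paths $R^*$ are alternating links of this wire, in a class with parameter $j-1$. By induction, they are $O(1)$-hit. ∎

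**Lemma 16.** *Let $x,x'$ be nonadjacent. The following families are $O(1)$-hit:*

(a) *the alternating paths that touch both $x$ and $x'$;*

(b) *the $(x,x')$-links that are concatenations of at most two alternating paths.*

*Proof.* (a) First hit the paths containing $x$ or $x'$. Every other path in the family contains an $(x,x')$-link. By Proposition 13, it meets one of $O(1)$ cliques or contains a link of one of $O(1)$ wires. That link is alternating, so Lemma 15 applies.

(b) Apply Proposition 13. For each resulting wire $(a,b,W)$, the one-vertex links lie in a clique. The family of all its other links is splice-closed, so Proposition 14 applies to it.

Every link of the wire touches $a$ and $b$. An end pair of first vertices forms a stable triple with $b$. An end pair of last vertices forms one with $a$. A merge vertex forms one with $a$ and $b$.

Consequently, every $(x,x')$-link meets one of $O(1)$ cliques or touches all three vertices of one of $O(1)$ stable triples. If the link consists of at most two alternating paths, one of them touches two vertices of the triple. Apply (a) to every pair in every triple. ∎

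For $Z\subseteq Y$, say that $t$ *sees $x$ past $Z$* if some alternating path in $G-N[Z]$ starts at $t$ and touches $x$ in $G$. Enlarging $Z$ can only destroy this relation.

**Lemma 17.** *There is a constant $\gamma$ such that, for all nonadjacent $x,x'$, there is $Z\subseteq Y$ with $|Z|\le\gamma$ such that no vertex sees both $x$ and $x'$ past $Z$.*

*Proof.* Take $Z$ from Lemma 16(b), and add at most two vertices so that $x,x'\in N[Z]$. Suppose that alternating paths $Q,Q'$ in $G-N[Z]$ have the same first vertex and touch $x,x'$, respectively. Truncate $Q$ at its first neighbour of $x$, and $Q'$ at its first neighbour of $x'$.

Neither path contains an $(x,x')$-link. Hence $x'$ has no neighbour in $Q$, and $x$ has none in $Q'$.

Let $q$ be the last vertex of $Q$ that touches $Q'$. Then $q\notin Q'$: otherwise $q$ would not be the last vertex of $Q$, and its successor would touch $Q'$. Let $q'$ be the last neighbour of $q$ in $Q'$.

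Follow $Q$ backward from its last vertex to $q$, and then follow $Q'$ from $q'$ to its last vertex. This gives an $(x,x')$-link that consists of two alternating paths and avoids $N[Z]$, a contradiction. ∎

*Proof of Theorem 2.* We first record a consequence of Fact B.

> (†) Every induced subgraph $H$ of $G$ has a set $X$ of at most $4d$ vertices such that each component of $H-N_H[X]$ contains at most $|T|/4$ vertices of $T$.

To prove this, put $T_H=T\cap V(H)$. Replace each vertex of $T_H$ by a clique of $M>|V(H)|$ twins. No hole contains two adjacent twins, so the new graph is even-hole-free. Apply Fact B and project the resulting set to $H$. After its closed neighbourhood is deleted, a component containing $k$ vertices of $T$ satisfies $2kM\le M|T_H|+|V(H)|$. Hence $k\le|T_H|/2$. Repeat this inside each of the at most three components that contain more than $|T|/4$ vertices of $T$. This proves (†).

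Put $m=48d$. Call a vertex $x$ *robust* if, for every $Z\subseteq Y$ with $|Z|\le m^2\gamma$, more than $|T|/m$ vertices of $T$ see $x$ past $Z$.

There are no $m$ pairwise nonadjacent robust vertices. Otherwise, let $Z$ be the union of the sets given by Lemma 17 for all their pairs. Past $Z$, each vertex of $T$ sees at most one of the $m$ vertices. Yet each of them is seen by more than $|T|/m$ vertices of $T$, which is impossible.

By Lemma 4(c), the robust vertices are covered by fewer than $2^m$ cliques. They are therefore contained in $N[Z_0]$ for some $Z_0\subseteq Y$ with $|Z_0|\le2^m$.

Apply (†) to $H=G-N[Z_0]$, obtaining $X$. No $x\in X$ is robust. So there is $Z_x\subseteq Y$ of size at most $m^2\gamma$ past which at most $|T|/m$ vertices of $T$ see $x$. Put
$$Z=Z_0\cup\bigcup_{x\in X}Z_x,\qquad c=2^m+4dm^2\gamma .$$
Then $|Z|\le c$.

Fix a vertex $v$, and let $t\in T$ be joined to $v$ by an alternating path in $G-N[Z]$. This path lies in $H$. If it avoids $N_H[X]$, then $t$ lies in the component of $H-N_H[X]$ containing $v$. Otherwise $t$ sees some $x\in X$ past $Z_x$. The number of such vertices $t$ is therefore at most
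$$\frac{|T|}{4}+4d\cdot\frac{|T|}{m}=\frac{|T|}{3}.$$
This proves Theorem 2, and with it Theorem 1. ∎
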